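\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\A{\mathbb A}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cT{\mathcal T}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fd{\mathfrak d}
\def\fe{\mathfrak e}\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fS{\mathfrak S}
\def\x{\mathbf x}\def\z{\mathbf z}\def\bu{\mathbf u}\def\bh{\mathbf h}\def\bt{\mathbf t}
\def\eps{\varepsilon}

\begin{document}
\title[Manin's conjecture for singular intersections of quadrics]{Manin's conjecture for intersections of two quadrics with conjugate singular points over number fields}
\author{Claude}
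\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\P^{n-1}$ be an intersection of two quadrics over a number field whose singular locus is a pair of conjugate points, not joined by a line in $X$. We prove the Manin--Peyre asymptotic formula for the rational points of $X$ for every $n\geq6$, and for $n=5$ under an irreducibility condition. This includes the threefolds of square determinant, where a logarithm appears and a thin set has to be removed. Over $\Q$, Arala treated $n\geq10$, and Browning and Munshi treated $n\geq9$ when the singular points are defined over $\Q(i)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a projective variety over a number field $k$. The Hasse Principle asks whether $X$ has a rational point as soon as it has a smooth point over every completion $k_v$. For Fano varieties, the conjecture of Manin and Peyre \cite{FMT,Peyre,BT} is a quantitative refinement: it predicts the number of rational points of bounded height in terms of the volumes of the sets $X(k_v)$. The table lists results of this kind for intersections of two quadrics in $\P^{n-1}$. In the singular cases, $K$ is the field of definition of two conjugate singular points.

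\begin{table}[htbp]
\caption{Asymptotic formulae for intersections of two quadrics}
\begin{tabular}{|c|c|c|c|}
\hline
$k$ & $n$ & Conditions & Author(s)\\ \hline
$\Q$ & $\geq10$ & non-singular & Li, Rydin Myerson \& Vishe \cite{LRV}\\
$\Q$ & $\geq9$ & non-singular & Kim \& Yeon \cite{KY}\\
any & $\geq11$ & non-singular & Molla \cite{Molla}\\
$\Q$ & $\geq9$ & $K=\Q(i)$ & Browning \& Munshi \cite{BM}\\
$\Q$ & $\geq10$ & $K$ imaginary & Arala \cite{Arala}\\
$\Q$ & $5$ & $K=\Q(i)$, various cases & de la Bret\`eche, Browning, Peyre, Tenenbaum \cite{BBP,BTe2}\\
$\Q$ & $5$ & any $K$ & Woo \cite{Woo}\\ \hline
\end{tabular}
\end{table}

In this paper we prove the conjecture for the varieties of \cite{BM,Arala} in every dimension at least $3$, over every number field $k$ and for every quadratic extension $K/k$. Suppose that the singular locus of $X$ consists of two points conjugate over $K$, and that the line through them does not lie in $X$. Completing squares as in \cite[\S1]{Arala} puts $X$ in the form
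\begin{equation}\label{X}
Q_1(\x)=F(\z),\qquad Q_2(\x)=0,
\end{equation}
where $Q_1,Q_2$ are quadratic forms in $n-2$ variables and $F$ is the binary norm form of $K/k$. The varieties
$$Y=\{Q_2=0\},\qquad V=\{Q_1=Q_2=0\}$$
in $\P^{n-3}$ are then smooth, of dimensions $d=n-4$ and $d-1$. If $n\geq6$, then $V$ is geometrically irreducible.

We say that we are in the \emph{split case} if $n=6$ and $\det Q_2$ is a square in $k$. If moreover $Y(k)\neq\emptyset$, then $Y\cong\P^1\times\P^1$, and the two rulings give two pencils of quadric surfaces on $X$. Let $Z\subseteq X(k)$ be the thin set of points lying on a member of either pencil whose determinant is a square in $K$ (possibly zero). In all other cases let $Z=\emptyset$.

Let $\cH=\prod_v\cH_v$ be any adelic height on $\P^{n-1}(k)$. Thus $\cH_v$ is a positive continuous function on $k_v^n\setminus\{0\}$ with $\cH_v(t\,\cdot)=|t|_v\cH_v(\cdot)$, and is the maximum norm for almost all $v$. Let $\omega_{X,v}$ be the measure on the smooth part of $X(k_v)$ given on each standard affine chart by the Leray form of \eqref{X} divided by $\cH_v^{n-4}$. Haar measures are normalised so that $\A/k$ has volume $1$, where $\A$ is the ring of adeles. Put $b=2$ if $n=5$ or in the split case, and $b=1$ otherwise. The Tamagawa number of $X$ is
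$$\tau_X=\Big(\operatorname*{Res}_{s=1}\zeta_k(s)\Big)^b\prod_{v\mid\infty}\omega_{X,v}(X(k_v))\prod_\fp\Big(1-\frac1{N\fp}\Big)^b\omega_{X,\fp}(X(k_\fp)),$$
with the primes ordered by norm.

\begin{thm}\label{main}
Let $k$ be a number field and let $X$ be given by \eqref{X}, with $Y$ and $V$ smooth of dimensions $n-4$ and $n-5$. Assume that $n\geq6$, or that $n=5$ and $V$ is irreducible over $K$. Then, as $B\to\infty$, the number of points of $X(k)\setminus Z$ with $\cH\leq B$ is
$$\begin{cases}
\big(\frac{1}{n-4}\tau_X+o(1)\big)B^{n-4}&\text{if $n\geq7$, or $n=6$ and $\det Q_2$ is not a square,}\\[2pt]
\big(\frac12\tau_X+o(1)\big)B^2\log B&\text{if $n=6$ and $\det Q_2$ is a square,}\\[2pt]
\big(\frac12\tau_X+o(1)\big)B\log B&\text{if $n=5$.}
\end{cases}$$
\end{thm}

These are the constants predicted in \cite{Peyre,BT}. Some set like $Z$ must be removed. If the determinant of a member of one of the pencils is a square in $K$ but not in $k$, and this quadric has a rational point, then it alone has $\gg B^2\log B$ points of height at most $B$. The same happens for the quadric bundles in \cite{BHB,BBH}.

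Since the height is arbitrary, Theorem \ref{main} is also an equidistribution statement, and it needs no analogue of the condition $Q_1\gg1$ imposed on the weights in \cite{Arala}. It is weaker than the results of \cite{BM,Arala} in one respect: we do not obtain a power saving in the error term. We also leave aside the surfaces with $V$ reducible over $K$, where a Brauer--Manin obstruction can occur; over $\Q$ they are covered by \cite{Woo}. The Hasse Principle itself is known for our varieties by \cite{CTSSD}.

We do not use the circle method. Projection to $Y$ reduces the problem to averaging a twisted divisor function at the values of $Q_1$ on $Y(k)$. This calls for the distribution of points of height $B$ to moduli of norm almost $B$. The main step is the following result, whose notation is explained in \S\ref{prelim}.

\begin{thm}\label{level}
Assume that $Y(k)\neq\emptyset$ and that we are not in the split case. There is $\delta>0$ such that, for every fixed $S$-test function $f$ and all $1\leq D\leq B$,
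$$\sum_{N\fd\leq D}\ \sum_{a\in V(\cO/\fd)}\Bigg|\sum_{\substack{y\in Y(k)\\y\equiv a\ (\mathrm{mod}\ \fd)}}f\Big(y,\frac{H(y)}B\Big)-\frac{I(f)B^d}{\#Y(\cO/\fd)}\Bigg|\ll B^d\Big(\frac DB\Big)^\delta(\log 2B)^\eps.$$
\end{thm}

For $d=1$ and $k=\Q$ this is essentially due to Daniel \cite{Daniel}; for single residue classes on quadrics see \cite{HSS}. We identify each residue class with the isotropic vectors of a Kneser neighbour \cite{Kneser} of the standard lattice, and show that few neighbours attached to $V$ have short isotropic vectors. The remaining moduli are treated with Hooley's $\Delta$-function, following de la Bret\`eche and Tenenbaum \cite{BTe2}. The cuspidal terms are estimated in absolute value by a sieve. This idea is taken from Woo \cite{Woo}, who attributes it to work of Heath-Brown and Holowinsky.

In \S\ref{prelim} we state the averages that we need (Proposition \ref{key}) and prove two general upper bounds. Sections \ref{points} and \ref{neigh} prove Theorem \ref{level}. The proof of Proposition \ref{key} is completed in \S\ref{middle} and, for the split case, in \S\ref{split}. We deduce Theorem \ref{main} in \S\ref{end}.

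\section{Preliminaries}\label{prelim}

Let $m=[k:\Q]$, let $\cO$ be the ring of integers of $k$, and let $\chi$ be the quadratic character of $K/k$. Absolute values satisfy the product formula. We write $|\fa|$ for the norm of an ideal, and $p=|\fp|$ for a prime $\fp$. The letter $C$ denotes large constants, $c$ and $\delta$ denote small positive ones, and $\eps>0$ is arbitrary.

If $Y(k)=\emptyset$, then $X(k)=\emptyset$, and $\tau_X=0$ by the Hasse--Minkowski theorem. So we may assume that $Q_1,Q_2$ have coefficients in $\cO$ and that
$$Q_2=x_0x_\infty-q(\x'),\qquad \x=(x_0,\x',x_\infty),$$
where $q$ is non-degenerate in $d$ variables. In the split case we take $q=x_1x_2$. Let $H(y)=\prod_v\|\x\|_v$ be the height on $Y$ given by the maximum norm at finite places and the Euclidean norm (squared, if $v$ is complex) at infinite ones. Define $\omega_{Y,v}$ and $\tau_Y$ as for $X$, with $b$ replaced by the Picard rank of $Y$. Let $\nu$ be the probability measure on $Y(\A)$ whose factors are proportional to the $\omega_{Y,v}$.

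Let $S_0$ be a large finite set of places. It contains the infinite places, the primes of small norm, the primes where $F$, $q$ or $V$ has bad reduction, and those where $\cH_v$ is not the maximum norm. Fix a finite $S\supseteq S_0$; implied constants may depend on it. The ideals $\fa,\fb,\fc,\fd,\fe,\fn$ are integral and coprime to $S$. Put
$$\eta(y)=\prod_{v\in S}\frac{|Q_1(\x)|_v}{\|\x\|_v^2},\qquad\chi_S(y)=\prod_{v\in S}\chi_v(Q_1(\x)).$$
For $y\in Y(k)\setminus V(k)$ let $\fn=\fn(y)$ be the ideal such that $\fd\mid\fn$ if and only if $y$ reduces to a point of $V(\cO/\fd)$. The product formula and reciprocity give
\begin{equation}\label{norm}
|\fn|=\eta(y)H(y)^2,\qquad\chi(\fn)=\chi_S(y).
\end{equation}
We write $\tau(\fn)$ for the number of divisors, and
$$r(\fn)=\sum_{\fd\mid\fn}\chi(\fd)\geq0,\qquad h(\fn)=\prod_{\fp\mid\fn}(1+p^{-1/4}),\qquad\rho(\fd)=\frac{\#V(\cO/\fd)}{\#Y(\cO/\fd)}.$$
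Let $\varpi$ be multiplicative, with $\varpi(\fp^e)=1$ if $d\geq2$ and $\varpi(\fp^e)=\#V(\cO/\fp)$ if $d=1$. By Hensel's Lemma and the Lang--Weil estimate,
$$\rho(\fp^e)=p^{1-e}\rho(\fp),\qquad\rho(\fp)=\varpi(\fp)/p+O(p^{-3/2}).$$
If $d=1$, then $V$ is the spectrum of a quartic field not containing $K$. So in all cases the prime ideal theorem gives
\begin{equation}\label{pnt}
\sum_{p\leq x}\varpi(\fp)\chi(\fp)^j\log p=1_{2\mid j}\,x+O(xe^{-c\sqrt{\log x}}).
\end{equation}
Likewise $\sum\chi(\fd)\rho(\fd)|\fd|^{-s}$ is an entire Hecke $L$-function at $1+s$ times a product which converges absolutely for $\Re s\geq-1/4$. Let $\fS=\fS_S$ be its value at $0$. Fix a real even $W\in C_c^\infty(\R)$ of integral $1$, and set $U(t)=\int_{\log t}^\infty W$. By Mellin inversion,
\begin{equation}\label{sing}
\sum_\fd\chi(\fd)\rho(\fd)U(|\fd|/R)=\fS+O(R^{-1/4}).
\end{equation}

A smooth function $f(y,t)$ on $Y(\A)\times\R_{>0}$ is a \emph{test function of complexity at most $M$} if it has three properties. It is supported on $1/M\leq t\leq M$. It depends on the finite part of $y$ only through its reduction modulo some ideal $\mathfrak m$ of norm at most $M$. Its archimedean derivatives, up to a large fixed order, are bounded by $M$. It is an \emph{$S$-test function} if it depends only on $t$ and $(y_v)_{v\in S}$. We set
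$$I(f)=\kappa_Y\iint f(y,t)t^{d-1}\,dt\,d\nu(y),\qquad\kappa_Y=\begin{cases}\tau_Y&\text{if }d\geq2,\\\tau_Y/2&\text{if }d=1.\end{cases}$$

In the split case write $y=(y_1,y_2)\in\P^1\times\P^1$, so that $Q_1$ is a form of bidegree $(2,2)$. Let $D_1(y_1)$ and $D_2(y_2)$ be the discriminants of $Q_1(y_1,\cdot)$ and $Q_1(\cdot,y_2)$. They are separable quartics. Let $Y^\circ$ be the set of $y\in Y(k)$ for which neither is a square in $K$. It is disjoint from $V(k)$, and its preimage is $X(k)\setminus Z$. Put $\cL=\log B$. Outside the split case put $Y^\circ=Y(k)\setminus V(k)$ and $\cL=1$.

\begin{prop}\label{key}
With sums taken over $y\in Y^\circ$, the following hold for $B\geq2$.
\begin{enumerate}[label=(\roman*)]
\item For some $c>0$ we have $\sum_{H(y)\leq B}r(\fn)\eta(y)^{-c}\ll B^d\cL$. If $d=1$, one may replace $r$ by $rh$.
\item If $f$ is an $S$-test function on whose support $\eta>0$ and $\chi_S=1$, then
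$$\sum_y f(y,H(y)/B)\,r(\fn)=(2\fS I(f)+o(1))B^d\cL.$$
\item Let $d\geq2$, and let $\Phi$ be multiplicative with $0\leq\Phi\leq r$ and $\sum_{p\leq x}\Phi(\fp)/p\leq\frac34\log\log x+O(1)$. Then $\sum_{H(y)\leq B}\Phi(\fn)=o(B^d\cL)$.
\end{enumerate}
\end{prop}

Call a function $\Phi\geq0$ \emph{moderate} if, for some $A$, we have $\Phi(\fa\fb)\leq\Phi(\fa)\tau(\fb)^A$ for all coprime $\fa,\fb$. Put
$$\Sigma_\Phi(B)=\frac1{\log B}\sum_{|\fa|\leq B}\frac{\mu^2(\fa)\varpi(\fa)\Phi(\fa)}{|\fa|}.$$
Our first lemma is a version for ideals of the bounds of Wolke, Shiu and Nair--Tenenbaum; compare \cite{NT,CKPS}.

\begin{lemma}\label{sieve}
Fix $0<\theta<1$ and a moderate $\Phi$. Let $(\fn_i)$ be a finite family of ideals of norm at most $B^3$, with weights $f_i\geq0$. Suppose that $0\leq N_0\ll N$ and
$$\sum_{\fd\mid\fn_i}f_i=\rho(\fd)N_0+O(NB^{-2\theta})\qquad(|\fd|\leq B^\theta).$$
Then $\sum_if_i\Phi(\fn_i)h(\fn_i)\ll N\Sigma_\Phi(B)$.
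\end{lemma}

\begin{proof}
Let $J$ be a large constant, $u_0=\lceil8/\theta\rceil$ and $u_1=\lfloor(\log B)/4J\rfloor$. For $\fn=\fn_i$, let $\fa_u$ be the part of $\fn$ composed of primes with $p\leq B^{1/u}$. If $|\fa_{u_1}|>B^{\theta/4}$, then $\fn$ has a divisor of norm $\asymp B^{\theta/4}$ composed of bounded primes. There are $O((\log B)^C)$ such divisors and $\Phi(\fn)h(\fn)\ll\Phi(1)B^\eps$, so these $\fn$ are negligible.

Otherwise let $u\geq u_0$ be the least integer with $|\fa_u|\leq B^{\theta/4}$, and put $\fa=\fa_u$. Then $\Phi(\fn)h(\fn)\leq C^u\Phi(\fa)h(\fa)$, with $C$ independent of $J$. If $u>u_0$, there is an ideal $\fc$ composed of primes with $B^{1/u}<p\leq B^{1/(u-1)}$ such that $\fa\fc\mid\fn$ and $B^{\theta/4}<|\fa\fc|\leq B^{\theta/2}$. If $u=u_0$, put $\fc=1$. We sift $\fn/\fa$ by the primes with $p\leq B^{1/u}$, using Selberg's sieve with level $B^{\theta/2}$. The total weight belonging to $(u,\fa,\fc)$ is
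$$\ll\rho(\fa\fc)\frac{Nu}{\log B}\prod_{\fp\mid\fa}\Big(1+\frac Cp\Big)+NB^{-3\theta/2+\eps}.$$
The second term is negligible, since $C^u\leq B^{\theta/8}$ for large $J$. We multiply the first by $(|\fa\fc|B^{-\theta/4})^\beta\gg1$, where $\beta=Ju/\log B\leq1/4$. The sum over $\fc$ is then $O_J(1)$. In the sum over $\fa$, the coefficient of $\Phi(\fa)$ is multiplicative. It equals $\varpi(\fp)/p+O_J(p^{-5/4}+\beta p^{-1}\log p)$ at $\fp$, and $O(p^{-3e/4})$ at $\fp^e$ for $e\geq2$. These $O$-terms, weighted by $\tau^A$, have bounded sum over $p\leq B^{1/u}$. As $\Phi$ is moderate, the total is $\ll_J N\Sigma_\Phi(B)\sum_uuC^ue^{-J\theta u/4}$. This series converges for large $J$.
\end{proof}

Define
$$\Delta(\fa)=\sup_u\#\{\fd\mid\fa:e^u\leq|\fd|\leq e^{u+1}\},\qquad\Delta_\chi(\fa)=\sup_u\Big|\sum_{\fd\mid\fa}\chi(\fd)W(u-\log|\fd|)\Big|.$$
Both are moderate. The next lemma is a weak form of results in \cite{HT,BTe1,Sofos}. We give a short proof by the method of those works.

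\begin{lemma}\label{delta}
For $\Phi=\Delta$ and for $\Phi=\Delta_\chi^2$ we have $\Sigma_\Phi(B)\ll(\log B)^\eps$.
\end{lemma}

\begin{proof}
Let $(l,\psi)$ be $(1,1)$ or $(2,\chi)$, and in this proof let $W$ be any real function in $C_c^\infty(\R)$. Put $G(u)=\sum_{\fd\mid\fa}\psi(\fd)W(u-\log|\fd|)$ and $M_i=M_i(\fa)=\int|G|^{li}$. For small $\vartheta>0$ write $\langle\Psi\rangle=\sum_\fa\mu^2(\fa)\varpi(\fa)\Psi(\fa)|\fa|^{-1-\vartheta}$. Fix a large even integer $e$. We have $\sup|G|^{le}\ll\int|G|^{le}+\int|G'|^{le}$, and $G'$ has the same shape as $G$. So it suffices to prove
$$E(\vartheta):=\langle M_e^{1/e}\rangle\ll\vartheta^{-\gamma},\qquad\gamma=4^{1/e},$$
and take $\vartheta=1/\log B$.

First, $\langle M_1\rangle\ll\vartheta^{-2}$. For $l=1$ this holds because $M_1\ll\tau$. For $l=2$, Plancherel's formula gives
$$\langle M_1\rangle\ll\int|\widehat W(\xi)|^2\prod_\fp\Big(1+\frac{\varpi(\fp)|1+\chi(\fp)p^{i\xi}|^2}{p^{1+\vartheta}}\Big)d\xi,$$
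and the product is $\ll\vartheta^{-2}(1+|\xi|)^C$ by the holomorphy of the $L$-function above.

For a prime $\fp$ we have
\begin{equation}\label{binom}
\int\big(G(u)+\psi(\fp)G(u-\log p)\big)^{le}du=2M_e+\sum_{0<j<le}\binom{le}j\psi(\fp)^j\phi_j(\log p),
\end{equation}
where $\phi_j(t)=\int G(u)^{le-j}G(u-t)^jdu$. If $\fp\nmid\fa$, the left side is $M_e(\fa\fp)$. Here $|\phi_j|\leq M_e$ and $\phi_j,\phi_j'\ll\tau^{le}$. If $l\mid j$, H\"older's inequality also gives
$$\int|\phi_j|\leq M_{j/l}M_{e-j/l}\leq M_1^{e/(e-1)}M_e^{(e-2)/(e-1)}.$$
Sum \eqref{binom} against the weights $\vartheta\varpi(\fp)p^{-1-\vartheta}\log p$, which have total mass $1+O(\vartheta)$. In the terms with $0<j<le$, the primes with $\log p\leq\vartheta^{-1/2}$ contribute $O(\vartheta^{1/2}M_e)$. For the other primes we use \eqref{pnt}. By Young's inequality the result is at most
$$3M_e+O\big(\vartheta^{e-1}M_1^e+\tau^{le}\exp(-c\vartheta^{-1/4})\big).$$
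Now write $\log|\fa|=\sum_{\fp\mid\fa}\log p$ in $-E'$, and apply H\"older's inequality to the sum over $\fp$. We get
$$-E'(\vartheta)\leq\gamma E(\vartheta)/\vartheta+O(\vartheta^{-2-1/e}).$$
Since $\gamma>1+1/e$, the function $\vartheta^\gamma E(\vartheta)$ stays bounded as $\vartheta\to0$.
\end{proof}

\section{Rational points on the quadric}\label{points}

We first count points on $Y$ with polynomial dependence on the test function. We use Poisson summation on a vector group, as in \cite{CLT}.

\begin{lemma}\label{count}
Outside the split case, for a test function $f$ of complexity at most $M$ and $T\geq1/2$,
$$\sum_{y\in Y(k)}f(y,H(y)/T)=I(f)T^d+O(M^CT^{d-1/4}).$$
\end{lemma}

\begin{proof}
If $d\leq2$, then $q$ is anisotropic and only one point has $x_0=0$. If $d\geq3$, the divisor bound shows that $O((MT)^{d-1+\eps})$ such points contribute. The other points are $y(\bu)=(1:\bu:q(\bu))$ with $\bu\in k^d$. Let $\tilde f(y,s)$ be the Mellin transform in $t$, and put
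$$\phi_s(\bu)=\tilde f(y(\bu),s)\prod_v\|(1,\bu,q(\bu))\|_v^{-s}\qquad(\bu\in\A^d).$$
For large $\Re s$ we have $\sum_{\bu\in k^d}\phi_s(\bu)=\sum_{\bh\in k^d}\widehat\phi_s(\bh)$. We continue the right side to $\sigma=\Re s\geq d-1/4$.

Each local integral converges absolutely there. Indeed, it is bounded by a multiple of the integral of $(|x_0|_v/\|\x\|_v)^{\sigma-d}$ against $\omega_{Y,v}$, and $x_0$ is a non-zero polynomial of degree at most $2$ in suitable charts. Translations in $\bu$ are induced by unipotent isometries of $Q_2$. Hence $\bh$ is confined to a fixed multiple of $\mathfrak m^{-1}\cO^d$. For the same reason, derivatives in $\bu_\infty$ extend to smooth vector fields on $Y$, and the derivatives of $\log\|(1,\bu,q(\bu))\|_v$ are bounded. So $j$ integrations by parts save a factor $((1+|s|)/(1+|\bh|))^j$.

At a prime $\fp\notin S$ not dividing $\mathfrak m$, the local factor is $(1-p^{-s})\sum_{e\geq0}I_ep^{-es}$, where
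$$I_e=\sum_{\substack{\bu\bmod\fp^e\\q(\bu)\equiv0}}\mathrm e_{\fp^e}(\bh\cdot\bu)$$
and $\mathrm e_{\fp^e}$ is a primitive additive character modulo $\fp^e$. Let $\bh\neq0$, and detect the congruence by characters. If $\fp\nmid\bh$, only primitive characters contribute, and the resulting Gauss sums give $|I_e|\leq p^{ed/2}$. If $d=2$, then $I_e$ is, up to sign, a Ramanujan sum at $q^*(\bh)$, where $q^*$ is the dual form; note that $q^*(\bh)\neq0$. If $d=1$ and $\fp\nmid\bh$, then $I_1=1$ and $I_e=0$ for $e\geq2$. So the local factor is $1+O(p^{-5/4})$, except at $O(\log(2M(1+|\bh|)))$ primes, where it is $O(1)$. The sum over $\bh\neq0$ is therefore holomorphic and $\ll M^C(1+|s|)^{-2}$.

For $\bh=0$ we have $I_e=p^{e(d-1)}(1+O(1/p))$ if $d\geq3$. If $d=2$, then $I_1=1+(1+\chi_q(\fp))(p-1)$ and $I_e\ll(e+1)p^e$, where $\chi_q\neq1$ is the character of the splitting field of $q$. If $d=1$, then $I_e=p^{\lfloor e/2\rfloor}$. Up to an absolutely convergent factor, the Euler product is respectively
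$$\zeta_k(s-d+1),\qquad\zeta_k(s-1)L(s-1,\chi_q),\qquad\zeta_k(2s-1).$$
The only pole is at $s=d$. Since $d\omega_{Y,v}=\|(1,\bu,q(\bu))\|_v^{-d}d\bu$, its residue is $\kappa_Y\int\tilde f(y,d)\,d\nu$. Mellin inversion finishes the proof.
\end{proof}

Viewing $\P^1$ as a conic, we obtain for its usual height
\begin{equation}\label{P1}
\sum_{y\in\P^1(k)}f(y,H(y)/A)=I_1(f)A^2+O(M^CA^{3/2}),\qquad I_1(f)=\tau_{\P^1}\iint f(y,t)\,t\,dt\,d\nu.
\end{equation}
In the split case $H(y)=H(y_1)H(y_2)$ and $\tau_Y=\tau_{\P^1}^2$.

It is important that the next bound does not lose a logarithm.

\begin{lemma}\label{V}
The number $N_V(R)$ of $y\in V(k)$ with $H(y)\leq R$ is $O(R^{d-1})$.
\end{lemma}

\begin{proof}
If $d=1$, then $V(k)=\emptyset$. Otherwise represent each $y$ by an integral vector of size $O(H(y)^{1/m})$ whose coordinates generate an ideal of bounded norm. Take a prime with $CR\leq p\ll R$, and sort the points into $O(R^{d-1})$ classes modulo $\fp$. If $\x\equiv t\mathbf y\pmod\fp$ for two of our vectors, then $\fp^2\mid Q_i(\x-t\mathbf y)$ for $i=1,2$. So both bilinear pairings of $\x$ and $\mathbf y$ lie in $\fp^2$. They have norm $O(R^2)$, hence vanish. Thus the points in a class span a linear subspace of $V$, of vector space dimension $j\leq(d+1)/2$ because $V$ is smooth. This settles $d=2$. It also settles $d=3$, where $V$ has at most $16$ lines, each with $O(R^2)$ points.

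Let $d\geq4$, so that $j\leq d-3/2$. Let $R'$ be the least height of a point of $V(k)$ in a given class. Consider the integral vectors of the subspace whose reduction lies on the line defined by the class. They form a lattice of rank $jm$ whose non-zero vectors have size $\gg R'^{1/m}$. So the class has $O((R/R')^{d-3/2})$ points. For every $i\geq1$ it follows that
$$N_V(R)\leq C2^{id}R^{d-1}+C\sum_{l\geq i}2^{l(d-3/2)}N_V(R/2^l).$$
Choose $i$ with $C\sum_{l\geq i}2^{-l/2}\leq1/2$ and use induction.
\end{proof}

\begin{lemma}\label{upper}
Let $\Phi$ be moderate. Outside the split case, for some $c>0$,
$$\sum_{y\in Y^\circ,\ H(y)\leq B}\Phi(\fn)h(\fn)\eta(y)^{-c}\ll B^d\Sigma_\Phi(B).$$
In the split case the same bound holds for the sum over $H(y_1)\asymp B_1$, $H(y_2)\asymp B_2$, where $B_1B_2=B$ and $B_1,B_2\geq B^\eps$. The constants then depend on $\eps$.
\end{lemma}

\begin{proof}
We may assume $H(y)\asymp B$. If $\eta\leq t\ll1$, then some factor of $\eta$ is $O(t^{1/\#S})$. So this set has a smooth majorant of complexity $O(t^{-C})$ and $\nu$-integral $O(t^{c_1})$, for some $c_1>0$. Let $t\geq B^{-\delta}$. Lemma \ref{count}, or \eqref{P1} applied twice, together with Lemma \ref{V}, verifies the hypothesis of Lemma \ref{sieve} for this weight, with $N=t^{c_1}B^d$ and a small $\theta$. We sum over dyadic $t$. There remain $O(B^{d-c_1\delta})$ points with $\eta\leq B^{-\delta}$. By \eqref{norm}, each contributes $O(\Phi(1)B^{3c})$.
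\end{proof}

This proves parts (i) and (iii) of Proposition \ref{key} outside the split case.

\section{Kneser neighbours}\label{neigh}

In this section and the next we exclude the split case. For $g\in\mathrm O(Q_2)(\A)$ put $H_g(y)=\prod_v\|g_v\x\|_v$, and let $\lambda(g)$ be the minimum of $1$ and all $H_g(y)$ with $y\in Y(k)$. For $P\geq1$ and a large constant $C_0$, set
$$\Xi_P(g)=\sum_{H_g(y)\leq C_0/P}H_g(y)^{-1}\quad\text{if }d\geq3,\qquad\Xi_P(g)=0\quad\text{if }d\leq2.$$

\begin{lemma}\label{twist}
Let $T\geq1/2$ and let $f$ have complexity at most $M$. Uniformly in $g$ and $P$,
\begin{align}
\sum_{y\in Y(k)}f(gy,H_g(y)/T)&=I(f)T^d+O\big((M/\lambda(g))^CT^{d-1/4}\big),\label{tw1}\\
\#\{y\in Y(k):H_g(y)\leq T\}&\ll T^{d+\eps}+T^{d-1+\eps}\big(P^{d-1}+P^{d-2}\Xi_P(g)\big).\label{tw2}
\end{align}
\end{lemma}

\begin{proof}
Choose coordinates with $Q_2=\sum_{i=1}^j\xi_i\xi_i'+q_0(\boldsymbol\xi_0)$ and $q_0$ anisotropic. Then $j=1$ if $d\leq2$, and $j\leq d-1$ if $d\geq3$. By reduction theory \cite{Borel}, we have $g=g_0\bt\gamma$ with $g_0$ in a fixed compact set and $\gamma\in\mathrm O(Q_2)(k)$. Here $\bt$ is trivial at finite places, and at every infinite place it multiplies $\xi_i$ by $t_i$ and $\xi_i'$ by $t_i^{-1}$, where $0<t_1\leq\dots\leq t_j\leq1$. We may take $\gamma=1$. Put $\lambda_i=t_i^m$; then $\lambda(g)\ll\lambda_1$.

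The sum in \eqref{tw1} is that of Lemma \ref{count} for the function $f\big(gy,t\prod_v\|g_v\x\|_v/\|\x\|_v\big)$, which has complexity $O((M/\lambda_1)^C)$. This change of variables preserves $t^{d-1}dt\,d\nu$, since isometries preserve the Leray form up to sign. This gives \eqref{tw1}.

For \eqref{tw2} we may take $g=\bt$. Each point counted has an integral representative with $\bt\x$ of size $O(T^{1/m})$. So $\xi_i$, $\xi_i'$ and the coordinates of $\boldsymbol\xi_0$ lie in balls in $k\otimes\R$ of volumes $\asymp T/\lambda_i$, $T\lambda_i$ and $T$. If all $\xi_i'$ vanish, then $\boldsymbol\xi_0=0$. This gives one point if $j=1$, and $O(T^j/\lambda_1\cdots\lambda_j)$ points in general.

Otherwise let $i$ be least with $\xi_i'\neq0$. Then $\xi_i$ is determined by the other coordinates. The $d+2-2i$ coordinates $\boldsymbol\xi_0,\xi_l,\xi_l'$ $(l>i)$ give a zero modulo $\xi_i'$ of a fixed non-degenerate form, and their balls are at least as large as that of $\xi_i'$. The proportion of zeros modulo $\fp^e$ of such a form, in at least one variable, is $O(p^{-\lceil e/2\rceil})$. So the proportions modulo $\xi_i'$ sum to $O(T^\eps)$ over $\xi_i'$. If $2i=d+2$, we simply note that $\xi_i'$ takes $O(T)$ values. The number of points is therefore
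$$\ll T^{i-1+\max(d+2-2i,1)+\eps}/\lambda_1\cdots\lambda_{i-1}.$$
This is $T^{d+\eps}$ for $i=1$, and $O(T^{d-1+\eps}/\lambda_1\cdots\lambda_j)$ for $i\geq2$.

Finally let $d\geq3$. There are $\gg P^{-j}/\lambda_1\cdots\lambda_j$ integral vectors supported on $\xi_1,\dots,\xi_j$ with $\bt\x$ of size at most $P^{-1/m}$. The non-zero ones represent points with $H_\bt(y)\ll1/P$, and each point occurs $O(1/PH_\bt(y))$ times. Hence $1/\lambda_1\cdots\lambda_j\ll P^j+P^{j-1}\Xi_P(g)$.
\end{proof}

To $a\in Y(\cO/\fd)$ we attach an element $g=g_a$, trivial away from $\fd$. Let $\fp^e\parallel\fd$ and let $\pi$ be a uniformiser. By Witt's theorem, some $\kappa\in\mathrm O(Q_2)(\cO_\fp)$ takes a lift of $a$ to $(1:\mathbf 0:0)$. Set $g_\fp=\mathrm{diag}(\pi^e,1,\dots,1,\pi^{-e})\kappa$. If $\x$ is a primitive vector at $\fp$ representing $y$, and $\kappa\x=(x_0,\x',x_\infty)$, put
$$w_\fp=\max(|x_0|_\fp,\ p^e\|\x'\|_\fp,\ p^{2e}|x_\infty|_\fp),\qquad w=w(y,a)=\prod_{\fp\mid\fd}w_\fp.$$
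Then
\begin{equation}\label{w}
|\fd|H_g(y)=wH(y).
\end{equation}
Write $\fd=\fd_1\fd_2$, where $\fd_1$ is the largest divisor modulo which $y\equiv a$. The equation $x_0x_\infty=q(\x')$ gives the following facts.
\begin{enumerate}[label=(\alph*)]
\item We have $w\geq|\fd_2|$, prime by prime, and $w_\fp=1$ for $\fp\nmid\fd_2$. If $d=1$, then $w=|\fd_2|^2$.
\item If $e=1$, then $w_\fp=p^2$ unless $a$ lies in the tangent hyperplane to $Y$ at $y$ modulo $\fp$.
\item Let $\beta_\fe$ be the indicator function of the points whose first coordinate vanishes modulo every prime dividing $\fe$. For $\fp\mid\fd$, we have $\beta_\fp(gy)=1$ if and only if $\fp\mid\fd_2$.
\end{enumerate}

Let $\cA$ be a set of pairs $(\fd,a)$ with $D\leq|\fd|<2D$ and $a\in Y(\cO/\fd)$. Put
$$\cT(R,E)=\#\{(\fd,a,y)\in\cA\times Y(k):w\geq E,\ wH(y)\leq R\}.$$

\begin{prop}\label{abstract}
Let $1\leq D\leq B$, and let $f_\fd$ be $S$-test functions of complexity at most $M$. Suppose that $\sum_\cA h(\fd)\ll\Theta D^d$, and that
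\begin{equation}\label{T}
\cT(R,E)\ll\Theta\big(R^d+1_{d\geq2}DR^{d-1}\big)E^{-1/8}\qquad(E\geq1,\ R\ll MB).
\end{equation}
Then
$$\sum_\cA\Bigg|\sum_{y\equiv a\ (\mathrm{mod}\ \fd)}f_\fd\Big(y,\frac{H(y)}B\Big)-\frac{I(f_\fd)B^d}{\#Y(\cO/\fd)}\Bigg|\ll M^C\Theta B^d(D/B)^\delta.$$
\end{prop}

\begin{proof}
Put $T=B/D$ and $E=T^{c}$ with $c$ small. Call a pair \emph{bad} if $\lambda(g_a)<1/E$. By \eqref{w} there are at most $\cT(2D/E,1)\ll\Theta D^d/E$ bad pairs. If $d\geq3$, summing over dyadic $R$ gives
$$\sum_\cA\Xi_1(g_a)\ll\sum_{R\ll D}\frac DR\cT(R,1)\ll\Theta D^d.$$
By \eqref{tw2} with $P=1$, the bad pairs contribute $\ll M^C\Theta B^dT^\eps(E^{-1}+T^{-1})$.

For any pair, \eqref{w}, (a) and (c) show that the sum over $y$ equals
$$\sum_{\fe\mid\fd}\mu(\fe)\sum_{y\in Y(k)}(\beta_\fe f_\fd)\big(gy,|\fd|H_g(y)/B\big).$$
Exactly $p^d$ points of $Y(\cO/\fp)$ have $x_0\neq0$. So the expected main term is $\sum_{\fe\mid\fd}\mu(\fe)I(\beta_\fe f_\fd)(B/|\fd|)^d$. For good pairs and $|\fe|\leq E$ we apply \eqref{tw1}, with total error $\ll(ME)^C\Theta B^dT^{-1/4}$. Since $\int\beta_\fp\,d\nu\ll1/p$, the part of the main term with $|\fe|>E$ is $\ll M^CT^dE^{-1/2}h(\fd)$ for each pair.

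It remains to bound the terms with $|\fe|>E$ in the sum itself. By (a) and (c), a triple $(\fd,a,y)$ occurs in them only if $w>E$, and then for $O(w^{1/16})$ ideals $\fe$. Dividing $w$ into dyadic ranges and using \eqref{T}, we bound their contribution by $M^C\Theta B^dE^{-1/16}$.
\end{proof}

\begin{lemma}\label{triples}
Let $\cA$ consist of all pairs with $D\leq|\fd|<2D$ and $a\in V(\cO/\fd)$. For $R,E\geq1$, the triples with $y\notin V(k)$ contribute $O(R^d(\log2R)^\eps E^{-1/4})$ to $\cT(R,E)$. Those with $y\in V(k)$ contribute $O(1_{d\geq2}DR^{d-1}E^{-1/8})$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{claim}
\sum_\cA w^{-d+1/4}\ll\Delta(\fn)h(\fn)\quad(y\notin V(k)),\qquad\sum_\cA w^{-d+9/8}\ll D\quad(y\in V(k)).
\end{equation}
If $y\notin V(k)$, then $\fd_1\mid\fn$, so for given $\fd_2$ there are at most $\Delta(\fn)$ choices of $\fd_1$. If $d=1$, there are at most $\tau(\fd_2)^2$ choices of $a$, and $w=|\fd_2|^2$. This proves the claim for $d=1$.

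Let $d\geq2$, and fix $y,\fd_1,\fd_2$. If $\fp^e\parallel\fd_2$, the $\fp$-component of $a$ can be chosen in $O(p^{e(d-1)})$ ways. If $e=1$ and $\fp\nmid\fd_1$, then by (b) only $O(p^{d-2})$ of these have $w_\fp\neq p^2$. This is because $V$ modulo $\fp$ is geometrically irreducible and lies in no hyperplane. Hence
$$\sum_aw^{-d+9/8}\leq|\fd_2|^{7/8}\gamma_{\fd_1}(\fd_2),$$
where $\gamma_\fa$ is multiplicative with $\gamma_\fa(\fp^e)=Cp^{-3e/4}$, except that $\gamma_\fa(\fp)=Cp^{-3/2}$ for $\fp\nmid\fa$. Note that $\sum_{\fd_2}\gamma_\fa(\fd_2)\ll h(\fa)$. The first bound in \eqref{claim} follows from $w\geq|\fd_2|$ and $\gamma_{\fd_1}\leq\gamma_\fn$. The second sum is $\ll\sum_{|\fd_1|\leq2D}(D/|\fd_1|)^{7/8}h(\fd_1)\ll D$.

A triple with $E\leq w<2E$ has $H(y)\leq R/E$. We sum \eqref{claim} over such $y$, using Lemmas \ref{upper} and \ref{delta} in the first case and Lemma \ref{V} in the second. This gives the bounds $E^{d-1/4}(R/E)^d(\log2R)^\eps$ and $E^{d-9/8}D(R/E)^{d-1}$. Now sum over dyadic ranges of $w$.
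\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
We have $\#V(\cO/\fd)\ll\varpi(\fd)h(\fd)|\fd|^{d-1}$, so $\sum_\cA h(\fd)\ll D^d$. By Lemma \ref{triples}, Proposition \ref{abstract} applies with $\Theta=(\log2B)^\eps$. We sum over dyadic $D$.
\end{proof}

\section{Divisors of middle size}\label{middle}

We now prove Proposition \ref{key}(ii) outside the split case. Put $L=\log B$.

\begin{lemma}\label{rare}
There is $c_0>0$ with the following property. If $T=L^{c_0}$, then only $O(B^dL^{-c_0})$ points $y\in Y^\circ$ have $H(y)\ll B$, $|\fn|\asymp B^2$, and a divisor $\fd\mid\fn$ with $B/T\ll|\fd|\ll BT$.
\end{lemma}

\begin{proof}
Let $\Omega'(\fn)=\sum_\fp\min(v_\fp(\fn),2)$. By Lemma \ref{upper} with $\Phi=(5/4)^{\Omega'}$, only $O(B^dL^{-1/40})$ points have $\Omega'(\fn)>\frac54\log L$. For the others, one of $\fd$ and $\fn/\fd$ has at most $\frac58\log L$ distinct prime factors. For $B/T\ll D\ll BT$, let $\mathcal D$ be the set of ideals with this property and norm in $[D,2D)$. Writing $\omega(\fd)$ for the number of prime factors, we have
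$$\sum_{\fd\in\mathcal D}\varpi(\fd)h(\fd)\leq L^{\frac58\log\frac85}\sum_{|\fd|<2D}\varpi(\fd)h(\fd)(5/8)^{\omega(\fd)}\ll DL^{\frac58\log\frac85-\frac38}\ll\alpha D,\qquad\alpha=L^{-1/20}.$$
Let $\cA$ consist of the pairs with $\fd\in\mathcal D$ and $a\in V(\cO/\fd)$, so that $\#\cA\ll\alpha D^d$.

For given $y$ and $\fd$, only $O(E^{d+1})$ choices of $a$ have $w<E$. By Lemmas \ref{V} and \ref{triples}, the points of $V(k)$ therefore contribute $\ll DR^{d-1}(\alpha E^{d+1}+E^{-1/8})$ to $\cT(R,1)$. Taking $E$ to be a small power of $L$, we get
$$\cT(R,1)\ll R^dL^\eps+\alpha^cDR^{d-1}\qquad(R\ll D).$$
Summing over dyadic $R\ll D/P$ gives $\sum_\cA\Xi_P(g_a)\ll D^d(L^\eps P^{1-d}+\alpha^cP^{2-d})$.

If $H(y)\ll B$ and $y\equiv a\pmod\fd$, then $H_{g_a}(y)\ll T$. By \eqref{tw2}, the number of $y$ for which $\fn$ has a divisor in $\mathcal D$ is
$$\ll T^{d+1}D^d\big(\alpha P^{d-1}+L^\eps P^{-1}+\alpha^c\big).$$
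Take $P=\alpha^{-1/d}$, sum over the $O(\log L)$ dyadic values of $D$, and choose $c_0$ small.
\end{proof}

Let $f$ be as in Proposition \ref{key}(ii). By \eqref{norm}, the points in the sum have $|\fn|\asymp B^2$ and $\chi(\fn)=1$. So the function $G(u)=\sum_{\fd\mid\fn}\chi(\fd)W(u-\log|\fd|)$ is symmetric about $\frac12\log|\fn|$. Its integral is $r(\fn)$, whence
\begin{equation}\label{hyp}
r(\fn)=2\sum_{\fd\mid\fn}\chi(\fd)U\Big(\frac{|\fd|}{|\fn|^{1/2}}\Big)=2\sum_{\fd\mid\fn}\chi(\fd)U\Big(\frac{|\fd|}{B/T}\Big)+2\int_{\log(B/T)}^{\frac12\log|\fn|}G(u)\,du.
\end{equation}
By Theorem \ref{level} and \eqref{sing}, the last sum over $\fd$ contributes $2\fS I(f)B^d+O(B^dT^{-\delta}L^\eps)$. The integral is $O(\Delta_\chi(\fn)\log L)$, and it vanishes unless $y$ is counted by Lemma \ref{rare}. By Cauchy's inequality and Lemmas \ref{upper} and \ref{delta}, it contributes $O(B^dL^{-c_0/2+\eps})$. This proves (ii), with a saving of a power of $\log B$.

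\section{The split case}\label{split}

Here the lines on $Y$ invalidate Lemma \ref{twist}, and we work on one line at a time. We consider boxes $H(y_1)\asymp B_1$, $H(y_2)\asymp B_2$, with $B=B_1B_2$. By symmetry we may assume $B_1\leq B_2$.

The curve $V$ contains no line, even modulo $\fp\notin S$, so the binary form $Q_1(y_1,\cdot)$ is primitive outside $S$. Let $\rho_{y_1}(\fd)$ be the proportion of its zeros in $\P^1(\cO/\fd)$. Then $\rho_{y_1}(\fp^e)\leq2p^{-\lceil e/2\rceil}$, and the mean of $\rho_{y_1}(\fd)$ over $y_1$ modulo $\fd$ is $\rho(\fd)$.

Call $y_1$ \emph{general} if $D_1(y_1)$ is not a square in $K$. Let $\chi_{y_1}$ be the product of $\chi$ with the character of $k(\sqrt{D_1(y_1)})$. For general $y_1$ it is non-trivial, with conductor of norm $O(H(y_1)^4)$. Comparing Euler factors outside $S$, we find
\begin{equation}\label{dir}
\sum_\fd\chi(\fd)\rho_{y_1}(\fd)|\fd|^{-s}=L^S(1+s,\chi)L^S(1+s,\chi_{y_1})E_{y_1}(s).
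\end{equation}
The Dirichlet series $E_{y_1}$ converges absolutely for $\Re s\geq-1/4$, with absolute sum $O(H(y_1)^\eps)$. Let $\fS(y_1)$ be the value of \eqref{dir} at $0$. Its Euler factors are local averages of $r$, so $0\leq\fS(y_1)\ll H(y_1)^\eps$.

\begin{lemma}\label{fibre}
Let $y_1$ be general, with $H(y_1)\asymp B_1\leq B_2$. Let $f$ be an $S$-test function of complexity at most $M\leq B$, on whose support $\eta\geq1/M$ and $\chi_S=1$. Then
$$\sum_{y_2}f(y,H(y_2)/B_2)\,r(\fn)=2\fS(y_1)I_1(f(y_1,\cdot))B_2^2+O\big(M^CB_2^{2+\eps}(B_1/B_2)^\delta\big).$$
\end{lemma}

\begin{proof}
The claim is trivial unless $B_2/B_1\geq CM$. We use the first identity in \eqref{hyp}. In it $|\fd|\ll MB_1B_2$, and by \eqref{norm} the weight $f_\fd=f\cdot U(|\fd|/|\fn|^{1/2})$ is a test function in $y_2$ of complexity $O(M^C)$. We apply Proposition \ref{abstract} to the conic $\P^1$, with $B_2^2$ in place of $B$. The set $\cA$ consists of the zeros of $Q_1(y_1,\cdot)$ modulo the $\fd$ in a dyadic range.

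To check the hypotheses, let $\fd'$ denote the part of $\fd$ composed of primes dividing $D_1(y_1)$. It takes $O(B^\eps)$ values. There are at most $\tau(\fd)|\fd'|$ zeros modulo $\fd$, so $\sum_\cA h(\fd)\ll B^\eps D$. The form has no rational zero, so for each $y_2$ there are $O(B^\eps)$ choices of $\fd_1\mid\fn$. Given $y_2,\fd_1,\fd_2$, there are at most $\tau(\fd_2)|\fd_2'|$ choices of $a$. Hence
$$\cT(R,E)\ll B^\eps R\sum_{E^{1/2}\leq|\fd_2|\leq2D}\frac{|\fd_2'|}{|\fd_2|^2}\ll B^{2\eps}RE^{-1/2}.$$
So we may take $\Theta=B^{2\eps}$, which gives the stated error.

The main term is $2B_2^2I_1$ applied to $f\sum_\fd\chi(\fd)\rho_{y_1}(\fd)U(|\fd|/R)$, where $R=\eta^{1/2}H(y_1)B_2t\gg B/M^2$. We use Mellin inversion in \eqref{dir}, move to $\Re s=-1/4$, and apply the convexity bound. The sum over $\fd$ is $\fS(y_1)+O(R^{-1/4}B_1^{1/2+\eps})$, which suffices.
\end{proof}

\begin{lemma}\label{average}
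There is $\delta_0>0$ such that, uniformly in $t\in k$, only $O(A^{2-\delta_0})$ points $y_1$ with $H(y_1)\ll A$ have $D_1(y_1)\in tk^2$. Moreover, for $S$-test functions $f$ on $\P^1$ of bounded complexity,
$$\sum_{y_1\text{ general}}f(y_1,H(y_1)/A)\,\fS(y_1)=\fS I_1(f)A^2+O(A^{2-\delta}).$$
\end{lemma}

\begin{proof}
For the first claim we use the square sieve. Let $P$ be a small power of $A$, and let $\epsilon_\fp(y_1)$ be the quadratic residue symbol of $D_1(y_1)$. By Hasse's bound its mean modulo $\fp$ is $O(p^{-1/2})$. For any $|a_\fp|\leq1$, \eqref{P1} therefore gives
$$\sum_{H(y_1)\ll A}\Big|\sum_{P<p\leq2P}a_\fp\epsilon_\fp(y_1)\Big|^2\ll A^2P.$$
Take $a_\fp=\epsilon_\fp(y_1^*)$, where $y_1^*$ is one of the points to be counted with $D_1(y_1^*)\neq0$. The inner sum is then $\gg P/\log P$ at every such point, and the claim follows.

Let $R$ be a small power of $A$, and put $\fS_R(y_1)=\sum_\fd\chi(\fd)\rho_{y_1}(\fd)U(|\fd|/R)\ll A^\eps$. By \eqref{P1}, \eqref{sing} and the first claim, the second claim holds with $\fS_R(y_1)$ in place of $\fS(y_1)$. Let $\kappa>0$ be small. Call one of the characters $\psi=\chi_{y_1}$ \emph{exceptional} if $|\sum_{|\fa|\leq x}\psi(\fa)|>x^{1-\kappa}$ for some $x\geq R^{1/2}$. If $\chi_{y_1}$ is not exceptional, then \eqref{dir} and the hyperbola method give
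$$\sum_{|\fd|\leq x}\chi(\fd)\rho_{y_1}(\fd)|\fd|\ll A^\eps x^{1-\kappa/2}\qquad(x\gg R).$$
Hence $\fS(y_1)=\fS_R(y_1)+O(A^\eps R^{-\kappa/2})$. By the first claim, it remains to show that $O(A^{C\kappa+\eps})$ characters are exceptional, with $C$ independent of $\kappa$.

A non-principal quadratic character whose modulus has norm $O(A^8)$ has partial sums $O(A^Cx^{1-c})$. So only $x\leq A^{C}$ matters. At the cost of a factor $2$ in the definition, we may restrict $x$ to $O(A^{C\kappa}\log A)$ values. The same bound and duality show that our $O(A^2)$ characters satisfy
$$\sum_\psi\Big|\sum_{|\fa|\leq N}a_\fa\psi(\fa)\Big|^2\ll N\sum|a_\fa|^2\qquad(N\geq A^{C_1})$$
for a large $C_1$. For each $x$ choose a bounded $l$ with $A^{C_1}\leq x^l\leq A^{2C_1}$, and apply this to the $l$-th power of the character sum. It shows that $O(A^{4C_1\kappa+\eps})$ characters are exceptional at $x$.
\end{proof}

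\begin{proof}[Proof of Proposition \ref{key} in the split case]
For (i) we show that every box contributes $O(B^2)$. If $B_1\geq B^{1/4}$, this is Lemma \ref{upper}. Let $B_1\leq B^{1/4}$. At each $v\in S$ the normalised forms $Q_1(y_1,\cdot)$ lie in a compact set of non-zero forms. So $\{y_2:\eta\ll t\}$ has measure $O(t^{c_1})$, uniformly in $y_1$. We apply Lemmas \ref{fibre} and \ref{average} with a cutoff to $\eta\asymp t$, $\chi_S=1$, of complexity $O(t^{-C})$. If $t\geq B^{-\delta}$ with $\delta$ small, the sum of $r(\fn)$ over this part of the box is $O(t^{c_1}B^2)$. By \eqref{P1}, only $O(B^{2-\delta'})$ points have $\eta\leq B^{-\delta}$, for some $\delta'>0$. We conclude as in Lemma \ref{upper}.

Now split the range $H(y)\asymp B$ into boxes by a smooth partition of unity $\sum\phi(H(y_1)/B_1)=1$, with $B_1$ running over the powers of $\exp(1)$. Then $\int\phi(t)\,dt/t=1$. Fix $\eps>0$. The boxes in which the smaller side is below $B^\eps$, or above $B^{1/2-\eps}$, contribute $O(\eps B^2\log B+B^2)$ to (ii) and (iii), with a constant independent of $\eps$.

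In (iii), each remaining box contributes $O_\eps(B^2(\log B)^{-1/4})$ by Lemma \ref{upper}. In (ii), consider a remaining box with $B_1\leq B_2$. By the first part of Lemma \ref{average}, applied to $D_2$, we may ignore the condition on $y_2$ in the definition of $Y^\circ$. We apply Lemmas \ref{fibre} and \ref{average} to the weight $f(y,t_1t_2)\phi(t_1)$, where $t_i=H(y_i)/B_i$. Up to a power-saving error, the box contributes
$$2\fS\tau_{\P^1}^2B^2\iiint f(y,t_1t_2)\phi(t_1)\,t_1t_2\,dt_1\,dt_2\,d\nu=2\fS I(f)B^2.$$
The case $B_1>B_2$ is symmetric. There are $(1-4\eps)\log B+O(1)$ remaining boxes, and we let $\eps\to0$.
\end{proof}

\section{End of the proof}\label{end}

By approximation we may assume that $\cH_v$ is smooth at infinite places and locally constant at finite ones. Let $\Psi\in C_c^\infty(\R_{>0})$, with Mellin transform $\widetilde\Psi$. For $y\in Y^\circ$ let $\mathcal N(y)$ be the sum of $\Psi(\cH/B)$ over the rational points of $X$ above $y$. It vanishes unless $H(y)\ll B$. Every point of $X(k)$ has $\x\neq0$. Those above $V(k)$ have $\z=0$ and are negligible by Lemma \ref{V}. So Theorem \ref{main} follows, by dyadic summation, from
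\begin{equation}\label{goal}
\sum_{y\in Y^\circ}\mathcal N(y)=\begin{cases}(\tau_X\widetilde\Psi(d)+o(1))B^d\cL&\text{if }d\geq2,\\(\frac12\tau_X\widetilde\Psi(1)+o(1))B\log B&\text{if }d=1.\end{cases}
\end{equation}

The fibre $\T_\x=\{F(\z)=Q_1(\x)\}$ is a torsor under the norm one torus $\T$ of $K/k$. We give it the invariant measures $|d\z/dF|_v$, and put $\theta_v=\cH_v(\x,\z)/\|\x\|_v$. Then $\omega_{X,v}$ is $\omega_{Y,v}$ times the fibre measure $\theta_v^{-d}|d\z/dF|_v$. Write $c_v=\omega_{X,v}(X(k_v))/\omega_{Y,v}(Y(k_v))$.

On $\T(\A)$ we use the Tamagawa measure. It is $L^S(1,\chi)^{-1}$ times the product of these measures at $v\in S$ and of the measures giving $\T(\cO_\fp)$ volume $1$ at $\fp\notin S$. The compact group $\T(\A)/\T(k)$ has volume $2$ by \cite{Ono}. If $\T_\x(\A)\neq\emptyset$, then Hasse's norm theorem gives a rational point, which identifies $\T_\x$ with $\T$. Poisson summation on $\T$ gives
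\begin{equation}\label{poisson}
\mathcal N(y)=\frac1{2L^S(1,\chi)}\sum_\psi\frac1{2\pi i}\int_{(3/2)}\widetilde\Psi(s)\Big(\frac B{H(y)}\Big)^s\prod_vJ_v(s,\psi)\,ds,\qquad J_v=\int_{\T_\x(k_v)}\theta_v^{-s}\psi_v,
\end{equation}
where $\psi$ runs over the characters of $\T(\A)/\T(k)$. If $\T_\x(\A)=\emptyset$, both sides are zero.

Only characters trivial on a fixed open subgroup of the finite adelic points contribute, and they are unramified outside $S_0$. Let $\|\psi\|$ be the size of the archimedean derivative of $\psi$. The number of contributing $\psi$ with $\|\psi\|\leq R$ grows polynomially in $R$. Let $3/4\leq\sigma=\Re s\leq3/2$. For $v\in S$ we have $\int\theta_v^{-\sigma}\ll1+|\log(|Q_1(\x)|_v/\|\x\|_v^2)|$. As $\T$ acts linearly on $(\x,\z)$, the invariant derivatives of $\log\theta_v$ are bounded at infinite places. Integration by parts gives, for every $A$,
\begin{equation}\label{JS}
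\prod_{v\in S}J_v\ll\Big(\frac{1+|s|}{1+\|\psi\|}\Big)^A\eta(y)^{-\eps}.
\end{equation}

Let $\fp\notin S$ and $e=v_\fp(\fn)$. If $\fp$ is inert, then $J_\fp=r(\fp^e)$. If $\fp$ splits, then $\T_\x$ is given by $z_1z_2=Q_1(\x)$. Up to a constant of modulus $1$,
$$J_\fp=\sum_{i\in\mathbb Z}\psi_\fp^i\,p^{-s\max(0,-i,i-e)},$$
where $\psi_\fp$ is the value of $\psi$ at a uniformiser. Define the Hecke character $\psi'(\alpha)=\psi(\alpha/\bar\alpha)$ of $K$. It is trivial on the ideles of $k$, and by Hilbert's Theorem 90 it is non-trivial if $\psi\neq1$. So its $L$-function is then entire. Up to a constant of modulus $1$, which equals $1$ for $\psi=1$,
\begin{equation}\label{JP}
\prod_{\fp\notin S}J_\fp=\frac{L^S(s,\psi')}{\zeta_k^S(2s)}\prod_{\substack{\fp^e\parallel\fn\\\fp\text{ inert}}}r(\fp^e)\prod_{\substack{\fp^e\parallel\fn\\\fp\text{ split}}}\Big(\sum_{i=0}^e\psi_\fp^i+O\big((e+1)p^{-\sigma}\big)\Big).
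\end{equation}

Below, $S$ will grow through the sets consisting of $S_0$ and all primes up to a given norm. We write $\eps_S$ for a quantity tending to $0$ as it does so. We write $\fn_0,\eta_0$ for $\fn,\eta$ defined with $S_0$, and $\theta_S=\prod_{v\in S}\theta_v$. Note that $\fS_S\to1$ and $L^S(1,\chi)\to1$. Averaging $(1-\chi(\fp)/p)J_\fp(d,1)$ over $Y(k_\fp)$ gives $c_\fp=1+O(p^{-3/2})$ if $d\geq2$, and $c_\fp=1+(1+\varpi(\fp)\chi(\fp))/p+O(p^{-2})$ if $d=1$. So the product defining $\tau_X$ converges.

\subsection*{The case $d\geq2$}
For $\psi\neq1$ take $S=S_0$. On $\sigma=3/2$ the product \eqref{JP} is $O(\Phi_\psi(\fn))$, uniformly in $\psi$. Here $\Phi_\psi$ is the multiplicative function which agrees with $r$ on prime powers, except that $\Phi_\psi(\fp)=\min(2,|1+\psi_\fp|+Cp^{-3/2})$ for split $\fp$. We have $|1+\psi_\fp|\leq\frac12(3+\Re\psi_\fp)$, and $L(s,\psi')$ is holomorphic at $1$. So $\Phi_\psi$ satisfies the hypothesis of Proposition \ref{key}(iii). We combine (i) and (iii) by Cauchy's inequality, and sum over dyadic ranges of $H(y)$, using $d>3/2$. This gives
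$$\sum_{H(y)\ll B}(B/H(y))^{3/2}\Phi_\psi(\fn)\eta(y)^{-\eps}=o(B^d\cL).$$
By (i) the left side is also $O(B^d\cL)$ uniformly in $\psi$. By \eqref{JS} and dominated convergence, all $\psi\neq1$ together contribute $o(B^d\cL)$.

The term $\psi=1$ is half the integral of $\Psi(\cH/B)$ over $\T_\x(\A)$. Now let $S$ be large. The part of the integral where $\theta_\fp>1$ for some $\fp\notin S$ is
$$\ll(B/H(y))^{3/2}r(\fn_0)\eta_0(y)^{-\eps}\sum_{\fp\notin S}p^{-3/2},$$
with a constant independent of $S$. By (i) it contributes $O(\eps_SB^d\cL)$. The rest equals $r(\fn)f_S(y,H(y)/B)$, where
$$f_S(y,t)=\frac1{2L^S(1,\chi)}\int_{\prod_{v\in S}\T_\x(k_v)}\Psi(t\theta_S).$$
This function is smooth where $\eta>0$, and is $O(t^{-3/2}\eta^{-\eps})$. It vanishes unless $\chi_S=1$ and $t\ll1$. By (i) we may cut it off smoothly where $t$ or $\eta$ is small, with an arbitrarily small error relative to $B^d\cL$. So (ii) holds for $f_S$. Its leading constant is
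$$2\fS_SI(f_S)=\frac{\fS_S}{L^S(1,\chi)}\widetilde\Psi(d)\,\tau_Y\prod_{v\in S}c_v=\tau_X\widetilde\Psi(d)+O(\eps_S).$$
This proves \eqref{goal} for $d\geq2$.

\subsection*{The case $d=1$}
In \eqref{poisson}, with $S=S_0$, move the line of integration to $\sigma=3/4$. By \eqref{JS}, \eqref{JP} and the convexity bound, the new integrals sum to $O((B/H(y))^{3/4}r(\fn_0)h(\fn_0)\eta_0^{-\eps})$. By (i) they contribute $O(B)$.

The only pole comes from $\psi=1$, at $s=1$, and its residue does not depend on $S$. Computing it from \eqref{JP} with a large $S$, we find that it equals
$$\widetilde\Psi(1)\frac B{H(y)}\Big(r(\fn)f_S(y)+O\big(\eps_S\,r(\fn_0)h(\fn_0)\eta_0^{-\eps}\big)\Big),\qquad f_S(y)=\frac12\operatorname*{Res}_{s=1}\zeta_k^S(s)\prod_{v\in S}J_v(1,1),$$
with an implied constant independent of $S$. By (i) the error contributes $O(\eps_SB\log B)$. We truncate $f_S$ as before and apply (ii) on dyadic ranges of $H(y)\ll B$. Since $\kappa_Y=\tau_Y/2$, we get
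$$\frac1{\log B}\sum_{H(y)\ll B}\frac{r(\fn)f_S(y)}{H(y)}\longrightarrow\fS_S\tau_Y\int f_S\,d\nu=\frac12\fS_S\,\tau_Y\operatorname*{Res}_{s=1}\zeta_k^S(s)\prod_{v\in S}c_v=\frac12\tau_X+O(\eps_S).$$
This proves \eqref{goal} for $d=1$, and completes the proof of Theorem \ref{main}. \qed

\end{document}
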